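\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\mom{\operatorname{mom}}

\begin{document}

\title{Amalgamation and Ramsey sets in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a finite form of Evans' higher amalgamation theorem, we show how to redistribute the entries of the common difference of a progression in a dense set, keeping their first few moments fixed. We deduce that if $p$ is not an even integer, then every finite subset of $\ell_p$ is Ramsey, even in the density sense. For even $p$, all sets of at most $p$ points are Ramsey, but $p+1$ collinear points are not. The result for collinear sets extends to a large class of Banach spaces. We also extend the theorem of Cook, Magyar and Pramanik on progressions with all large $\ell_p$-gaps to progressions of any length.
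\end{abstract}
\maketitle

\section{Introduction}

In \cite{Ev}, Evans shows that, in the presence of a suitable measure, an amalgamation problem with enough degenerate solutions has a set of solutions of positive measure. His proof rests on Towsner's version \cite{Tow} of the Hypergraph Removal Lemma. We iterate a finite case of this principle (Theorem \ref{amalg}) to obtain an amalgamation result for progressions (Theorem \ref{main}). From this we solve the $\ell_p$ version of the Euclidean Ramsey problem for every $p$ which is not an even integer.

Let $1\le p<\infty$ and write $\ell_p^n$ for $\R^n$ with the $\ell_p$-norm. A finite set $P\subset\ell_p^l$ is \emph{Ramsey} if, for any given number of colours, there is $n$ such that every colouring of $\ell_p^n$ has a monochromatic isometric copy of $P$. No measurability is assumed. We say that $P$ is \emph{density Ramsey} if for every $\epsilon>0$ there is a finite non-empty set $X$ in some $\ell_p^n$ such that every $A\subseteq X$ with $|A|\ge\epsilon|X|$ contains such a copy. This implies that $P$ is Ramsey. Working in finite dimensions loses nothing, as every finite subset of $\ell_p$ or $L_p$ embeds isometrically in some $\ell_p^l$ \cite{Ball}.

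\begin{theorem}\label{lp}
Let $1\le p<\infty$ and let $P\subset\ell_p^l$ be finite.
\begin{enumerate}
\item If $p$ is not an even integer, then $P$ is density Ramsey.
\item If $p$ is an even integer and each coordinate takes at most $p$ values on $P$ (for example, if $|P|\le p$), then $P$ is density Ramsey.
\item If $p$ is an even integer and $P$ contains $p+1$ collinear points, then $P$ is not Ramsey.
\end{enumerate}
In \textup{(i)} and \textup{(ii)} the copy of $P$ can be taken to be its image under an affine isometric embedding of $\ell_p^l$.
\end{theorem}

The Euclidean problem goes back to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGM}, who showed that bricks are Ramsey and that Ramsey sets lie on spheres. Further Ramsey sets were found by Frankl and R\"odl \cite{FR} and K\v{r}\'{\i}\v{z} \cite{Kriz}, amongst others. Kupavskii and Sagdeev \cite{KuS} proved that in the maximum norm every finite set is Ramsey. The same is true for $p=1$, because a finite $\ell_1$-metric embeds in a brick. In both of these cases the copy of a collinear set is allowed to bend. For $1<p<\infty$ strict convexity forbids this. To our knowledge it was not known, for any such $p\ne2$, whether three equally spaced collinear points are Ramsey.

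In the other direction, Kirova and Sagdeev \cite{KiS} showed that every finite-dimensional normed space has a two-colouring with no long monochromatic progression of unit gap. In Remarks \ref{two} we note that for $\ell_p^n$ the length can be made independent of $n$ exactly when $p$ is an even integer. For general norms we have the following.

\begin{theorem}\label{banach}
Let $Y$ be a real Banach space in which $\ell_p$ is finitely representable, for some $p\in[1,\infty)$ which is not an even integer. For every finite $S\subset\R$ and $\epsilon>0$ there is a finite non-empty $X\subset Y$ such that every $A\subseteq X$ with $|A|\ge\epsilon|X|$ contains a set $\{x+td:t\in S\}$ with $\|d\|=1$.
\end{theorem}

The closest earlier positive results concern measurable sets in a fixed dimension. Cook, Magyar and Pramanik \cite{CMP} proved that, for $1<p<\infty$, $p\ne2$ and $n$ large, a set of positive upper density in $\R^n$ contains three-term progressions with every sufficiently large $\ell_p$-gap. Durcik, Kova\v{c} and Rimani\'c \cite{DKR} extended this to three-point corners. For longer progressions, Durcik and Kova\v{c} \cite{DK} proved that the gaps in a dense subset of the unit cube fill out an interval. These papers leave open the statement about all large gaps for longer progressions, which is the case $\phi_j(d)=(j-1)d$ of our last result.

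\begin{theorem}\label{meas}
Let $k\ge2$, $p\in[1,\infty)\setminus\{1,\dots,k-1\}$ and $n\ge3\cdot2^{k+1}$. Let $\phi_1,\dots,\phi_k:\R^n\to\R^l$ be linear and let $A\subseteq\R^l$ be measurable, of positive upper Banach density. Then for every sufficiently large $\lambda$ there are $x\in\R^l$ and $d\in\R^n$ with $\|d\|_p=\lambda$ and $x+\phi_j(d)\in A$ for all $j$.
\end{theorem}

Here is the idea behind Theorem \ref{lp}. Szemer\'edi's Theorem supplies progressions whose difference is $r$ times a vector of our choice, but gives no control over $r$ beyond an upper bound. We correct the length of the difference afterwards. To do this, we regard the progressions already found as the degenerate solutions of an amalgamation problem. The generic solutions are then progressions whose differences have a different distribution of entries. Such a step cannot change the moments of order less than $k$, where $k$ is the number of points. However, repeated steps can multiply the $p$-th absolute moment by an arbitrarily large factor, unless $|t|^p$ is a polynomial of degree less than $k$.

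We do not classify the Ramsey sets for even $p$, and we have nothing new to say about them when $p=2$. As the Removal Lemma is applied many times, the dimensions obtained in Theorem \ref{lp} are very large.

Section \ref{sec2} contains the amalgamation results. In Section \ref{sec3} we deduce Theorems \ref{lp} and \ref{banach}. Theorem \ref{meas} is proved in Section \ref{sec4}, which uses from Section \ref{sec2} only Lemma \ref{szem} and a change of variables.

\section{An amalgamation theorem for progressions}\label{sec2}

\subsection{Cylinder intersections and correlations}

Fix $k\ge2$. If $H$ is a finite abelian group, let $\pi_j:H^k\to H^{k-1}$ omit the $j$-th coordinate. A \emph{cylinder intersection} is a set $B=\bigcap_{j\le k}\pi_j^{-1}(B_j)$ with $B_j\subseteq H^{k-1}$. The degenerate tuples will be those in
\[E=\{h\in H^k:h_1+\dots+h_k=0\}.\]
Each $\pi_j$ is a bijection from $E$ to $H^{k-1}$.

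We use the Hypergraph Removal Lemma in the following form (\cite{Gow,NRS,RS}; see also \cite{Tao1}). For every $\theta>0$ there is $\rho_0>0$, depending only on $k$ and $\theta$, such that if $|B|<\rho_0|H|^k$, then $B$ can be made empty by deleting fewer than $\theta|H|^{k-1}$ elements from each $B_j$. The next result is a finite case of Theorem 2.4 of \cite{Ev}.

\begin{theorem}\label{amalg}
For every $\eta>0$ there is $\rho_0(\eta)>0$, independent of $H$, such that every cylinder intersection $B$ with $|B\cap E|\ge\eta|E|$ has $|B|\ge\rho_0(\eta)|H|^k$.
\end{theorem}

\begin{proof}
Take $\theta=\eta/k$. Deleting one element from $B_j$ removes at most one point of $B\cap E$. So if $|B|<\rho_0|H|^k$, then $|B\cap E|<\eta|E|$.
\end{proof}

\begin{definition}
Let $I$ be a finite set. A \emph{correlation function} on $\Z^I$ is a function
\[c(d)=\frac1{|G|}\,\bigl|\{x\in G:x+\phi_j(d)\in A\text{ for all }j\le k\}\bigr|,\]
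where $G$ is a finite abelian group, $A\subseteq G$, and $\phi_1,\dots,\phi_k:\Z^I\to G$ are homomorphisms. A set $D\subseteq\Z^I$ is \emph{$\epsilon$-recurrent} if every correlation function with $c(0)\ge\epsilon$ is non-zero somewhere on $D$.
\end{definition}

Note that $c(0)=|A|/|G|$, and that $d\mapsto c(rd)$ is again a correlation function, for $r\in\Z$. All random objects in this section take finitely many values. The change of variables in the next proof is the usual one for deducing Szemer\'edi's Theorem from removal (cf.\ \cite{Sol} and Section 3.1 of \cite{Ev}).

\begin{lemma}\label{generic}
For every $\eta>0$ there is $\rho(\eta)>0$, depending only on $k$ and $\eta$, with the following property. Let $c$ be a correlation function on $\Z^I$. Let $(d_0,a_1,\dots,a_k)$ be a random tuple, with $d_0\in\Z^I$ and $a_i$ an arbitrary function $H\to\Z^I$. Put $d(h)=d_0+\sum_ia_i(h_i)$. Then
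\[\E\,\E_{h\in E}\,c(d(h))\ge\eta\quad\text{implies}\quad\E\,\E_{h\in H^k}\,c(d(h))\ge\rho(\eta).\]
\end{lemma}

\begin{proof}
Substitute $x=y-\sum_i\phi_i(a_i(h_i))$ in the definition of $c(d(h))$. Then
\[x+\phi_j(d(h))=y+\phi_j(d_0)+\sum_{i\ne j}(\phi_j-\phi_i)(a_i(h_i)),\]
which does not involve $h_j$. So, given the random tuple and $y\in G$, the set $B$ of those $h$ for which all $k$ of these points lie in $A$ is a cylinder intersection. With $y$ uniform, the two averages in the statement are the expectations of $|B\cap E|/|E|$ and $|B|/|H|^k$. The first of these ratios is at least $\eta/2$ with probability at least $\eta/2$. By Theorem \ref{amalg} we can take $\rho(\eta)=\frac\eta2\rho_0(\frac\eta2)$.
\end{proof}

We also need a standard form of the multidimensional Szemer\'edi Theorem \cite{FK}.

\begin{lemma}\label{szem}
For every $\epsilon>0$ there are $m\ge1$ and $\delta>0$, depending only on $k$ and $\epsilon$, such that if $T_1,\dots,T_k$ are commuting measure-preserving transformations of a probability space and $\mu(A)\ge\epsilon$, then
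\[\sum_{r=1}^m\mu\bigl(T_1^{-r}A\cap\dots\cap T_k^{-r}A\bigr)\ge\delta.\]
In particular, $\sum_{r=1}^mc(rd)\ge\delta$ for every correlation function with $c(0)\ge\epsilon$ and every $d$.
\end{lemma}

\begin{proof}
By \cite{FK}, choose $m$ so that every subset of $\{1,\dots,m\}^k$ of density at least $\epsilon/2$ contains points $z,z+re_1,\dots,z+re_k$ with $1\le r\le m$. The set of $z$ with $T_1^{z_1}\cdots T_k^{z_k}x\in A$ has this density for a set of $x$ of measure at least $\epsilon/2$. Summing over $z$ and $r$ gives the result with $\delta=\epsilon/(2m^k)$. For the last statement, let $T_j$ be translation by $\phi_j(d)$.
\end{proof}

\subsection{Changing the entries of the difference}

A \emph{profile} is a finitely supported function $\tau:\Z\to\Z_{\ge0}$. We write $[a]$ for the indicator function of $a\in\Z$, and $|\tau|=\sum_a\tau(a)$. The \emph{moment} of order $i$ is $\sum_a\tau(a)a^i$. Let $Z(\tau)\subset\Z^{|\tau|}$ be the set of vectors in which each integer $a$ occurs exactly $\tau(a)$ times. This is a single orbit under permutations of the coordinates.

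\begin{theorem}\label{main}
Suppose the non-zero profiles $\sigma,\sigma'$ have the same moments of orders $0,\dots,k-1$. Then there is a profile $\kappa$ such that, for all integers $M\ge1$ and all $\eta>0$, there is an integer $L\ge1$ with the following property. Put
\[\tau=L(\kappa+M\sigma),\qquad\tau'=L(\kappa+M\sigma'),\qquad n=|\tau|=|\tau'|.\]
If $c$ is any correlation function on $\Z^I\times\Z^n$ and $v$ is a random element of $\Z^I$, then
\[\E_v\E_{z\in Z(\tau)}\,c(v,z)\ge\eta\quad\text{implies}\quad\E_v\E_{z\in Z(\tau')}\,c(v,z)>0.\]
\end{theorem}

\begin{remarks}
The role of $\kappa$ is to provide a stock of entries for the intermediate steps. As it does not depend on $M$, its contribution can be made negligible. It is also important that the conclusion concerns vectors with exactly the profile $\tau'$, since this is what will give exact distances.
\end{remarks}

We first treat a single step. For $a\in\Z$, let $e_a$ be the sum of the profiles $[a+\omega_1+\dots+\omega_k]$ over all $\omega\in\{0,1\}^k$ of even weight, and let $o_a$ be the corresponding sum over odd weights. Thus $|e_a|=|o_a|=2^{k-1}$. Given $L$, $c$ and $v$, and a profile $\theta$ with $L|\theta|=n$, write
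\[\gamma(\theta)=\E_v\E_{z\in Z(L\theta)}\,c(v,z).\]

\begin{lemma}\label{step}
Suppose $L\ge2$ is a power of two and $\theta\ge2(e_a+o_a)$. If $\gamma(\theta)\ge\eta$, then for either choice of sign
\[\gamma\bigl(\theta\pm(e_a-o_a)\bigr)\ge\rho(\eta/2)-1/L.\]
\end{lemma}

\begin{proof}
We start with the minus sign. Write $L=2^{N-k}$ and let $H=\F_2^N$. For $\xi,h\in H$, regard the dot product $\langle\xi,h\rangle$ as an integer in $\{0,1\}$. Fix $z_0\in Z(L(\theta-2e_a))$, a vector of length $n-2^N$. For $h\in H^k$ define
\[z(h)=\Bigl(z_0,\ \bigl(a+\langle\xi,h_1\rangle+\dots+\langle\xi,h_k\rangle\bigr)_{\xi\in H}\Bigr)\in\Z^n.\]
Let $\pi$ be a uniformly random permutation of the $n$ coordinates, independent of $v$. Then $d(h)=(v,\pi z(h))$ has the form required in Lemma \ref{generic}.

Suppose $h\in E$ and $h_1,\dots,h_{k-1}$ are linearly independent. As $\xi$ varies, the vector $(\langle\xi,h_i\rangle)_{i\le k}$ takes each value of even weight $2L$ times, and no other value. So $z(h)\in Z(L\theta)$. If instead $h_1,\dots,h_k$ are linearly independent, this vector takes each value in $\{0,1\}^k$ exactly $L$ times. So $z(h)\in Z(L(\theta-e_a+o_a))$. The proportion of exceptional $h$, in $E$ or in $H^k$ respectively, is less than $2^{k-N}=1/L$. Hence
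\[\E\,\E_{h\in E}\,c(d(h))\ge\eta/2\quad\text{and}\quad\E\,\E_{h\in H^k}\,c(d(h))\le\gamma(\theta-e_a+o_a)+1/L.\]
Lemma \ref{generic} now gives the result.

For the plus sign, take $z_0\in Z(L(\theta-2o_a))$ and replace $\langle\xi,h_k\rangle$ by $1-\langle\xi,h_k\rangle$. This interchanges even and odd weights.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $[a]$ with the Laurent monomial $\zeta^a$. Then $e_a-o_a=\zeta^a(1-\zeta)^k$. The hypothesis says that $\sigma'-\sigma$ vanishes to order at least $k$ at $\zeta=1$, so it is divisible by $(1-\zeta)^k$ in $\Z[\zeta,\zeta^{-1}]$. Thus, allowing repetitions,
\[\sigma'-\sigma=\sum_{i=1}^q\pm(e_{a_i}-o_{a_i}).\]
Let $\kappa=3\sum_{i=1}^q(e_{a_i}+o_{a_i})$.

For $0\le t<M$, adding the $q$ terms one at a time leads from $\kappa+(M-t)\sigma+t\sigma'$ to $\kappa+(M-t-1)\sigma+(t+1)\sigma'$. Every profile along the way is at least $\frac23\kappa$, so each step is of the kind allowed in Lemma \ref{step}. We therefore pass from $\kappa+M\sigma$ to $\kappa+M\sigma'$ in $Mq$ such steps.

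Let $\eta_0=\eta$ and $\eta_{i+1}=\frac12\rho(\eta_i/2)$. Choose a power of two $L\ge2$ with $1/L\le\eta_i$ for all $i\le Mq$. By Lemma \ref{step}, the value of $\gamma$ after $i$ steps is at least $\eta_i$. In particular, $\gamma(\kappa+M\sigma')>0$.
\end{proof}

We now allow one block of coordinates for each value of $r$ which Lemma \ref{szem} might produce.

\begin{corollary}\label{rec}
Let $\epsilon>0$ and take $m,\delta$ from Lemma \ref{szem}. Let $\tau,\tau',n$ be as in Theorem \ref{main}, with any $M$ and with $\eta=\delta/m$. For $1\le r\le m$ put
\[D_r=\{(rz_1,\dots,rz_m):z_r\in Z(\tau')\text{ and }z_s\in Z(\tau)\text{ for }s\ne r\}\subset\Z^{mn}.\]
Then $D=D_1\cup\dots\cup D_m$ is $\epsilon$-recurrent.
\end{corollary}

\begin{proof}
Suppose $c(0)\ge\epsilon$. Averaging Lemma \ref{szem} over $z\in Z(\tau)^m$, we find $r\le m$ with $\E_z\,c(rz)\ge\delta/m$. Apply Theorem \ref{main} to the correlation function $z\mapsto c(rz)$, with $v=(z_s)_{s\ne r}$. This shows that $c$ is non-zero somewhere on $D_r$.
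\end{proof}

\section{Applications to normed spaces}\label{sec3}

\subsection{Collinear sets}

In this subsection we assume that \emph{$p$ is not an even integer less than $k$}. For a profile $\tau$, let $\mom_p(\tau)=\sum_a\tau(a)|a|^p$. This is the value of $\|z\|_p^p$ for $z\in Z(\tau)$.

\begin{lemma}\label{moments}
For every $R>0$ there are profiles $\sigma,\sigma'$ with the same moments of orders $0,\dots,k-1$ and with $\mom_p(\sigma')>R\mom_p(\sigma)$.
\end{lemma}

\begin{proof}
Let $J$ be the set of even integers $j$ with $0<j<k$, so that $p\notin J$. For an integer $b\ge2$ consider
\[C(\zeta)=\pm\prod_{j\in J}(\zeta-b^j)=\sum_ic_i\zeta^i.\]
Expanding the product at $\zeta=b^p$ gives $2^{|J|}$ terms. One of them has absolute value $b^u$, where $u=\sum_{j\in J}\max(p,j)$. Choose the sign of $C$ so that this term is positive. As $p\notin J$, each other term is $o(b^u)$ as $b\to\infty$. Hence
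\[C(b^p)=(1+o(1))b^u\quad\text{and}\quad\sum_{c_i<0}|c_i|\,b^{ip}=o(b^u).\]

Let $\nu=\sum_ic_i([b^i]+[-b^i])-2C(1)[0]$. Its moment of order $0$ vanishes by construction, and its odd moments vanish by symmetry. Its moment of order $j\in J$ is $2C(b^j)=0$. Let $\sigma'$ and $\sigma$ be the positive and negative parts of $\nu$. Then $\mom_p(\sigma')\ge2C(b^p)$ and $\mom_p(\sigma)=o(b^u)$, so any large $b$ will do.
\end{proof}

\begin{proposition}\label{unit}
For every $\epsilon>0$ there are a finite $\epsilon$-recurrent set $D\subset\Z^{mn}$, as in Corollary \ref{rec}, and an injective linear map $\Phi:\R^{mn}\to\ell_p^{mn}$ such that $\|\Phi d\|_p=1$ for all $d\in D$.
\end{proposition}

\begin{proof}
Take $m$ from Lemma \ref{szem}, then $\sigma,\sigma'$ from Lemma \ref{moments} with $R=m^{p+1}$, and then $\kappa$ from Theorem \ref{main}. Choose $M$ so large that
\[\mom_p(\kappa+M\sigma')>R\mom_p(\kappa+M\sigma).\]
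Now take $\tau,\tau',D$ from Corollary \ref{rec}. With $\alpha=\mom_p(\tau)$ and $\beta=\mom_p(\tau')$, we have $\beta>m^{p+1}\alpha$.

For positive $w_1,\dots,w_m$, let $\Phi_w(z_1,\dots,z_m)=(w_1^{1/p}z_1,\dots,w_m^{1/p}z_m)$. If $d\in D_r$, then
\begin{equation}\label{weights}
\|\Phi_wd\|_p^p=r^p\bigl(\alpha W+(\beta-\alpha)w_r\bigr),\qquad\text{where }W=w_1+\dots+w_m.
\end{equation}
The $m$ right-hand sides define an invertible linear function of $w\in\R^m$. They are all equal to $1$ when
\[W=\frac{\sum_{r\le m}r^{-p}}{\beta+(m-1)\alpha}\qquad\text{and}\qquad w_r=\frac{r^{-p}-\alpha W}{\beta-\alpha}.\]
Since $\alpha W\le m\alpha/\beta<m^{-p}$, these $w_r$ are positive.
\end{proof}

\begin{lemma}\label{box}
Let $D\subset\Z^I$ be finite and $\epsilon$-recurrent, let $\Phi$ be a linear map from $\R^I$ to a real vector space $Y$, and let $t_1,\dots,t_k\in\R$. There is a finite non-empty $X\subset Y$ such that every $A\subseteq X$ with $|A|\ge2\epsilon|X|$ contains a set $\{x+t_j\Phi d:j\le k\}$ with $x\in Y$ and $d\in D$.
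\end{lemma}

\begin{proof}
The subgroup of $Y$ generated by the sets $t_j\Phi(\Z^I)$ is finitely generated and torsion-free, so we identify it with $\Z^g$. Let the integer $K$ bound the absolute values of the coordinates of $(t_j-t_1)\Phi d$, for $j\le k$ and $d\in D$. Put $X=\{1,\dots,Q\}^g$ and $G=(\Z/(Q+K)\Z)^g$, with $Q$ so large that $|X|\ge|G|/2$. Let $\phi_j:\Z^I\to G$ be the reduction of $t_j\Phi$.

The image of $A$ in $G$ has density at least $\epsilon$. So there are $d\in D$ and $y_1,\dots,y_k\in A$ with $y_j-y_1\equiv(t_j-t_1)\Phi d$ modulo $Q+K$. The two sides differ by less than $Q+K$ in each coordinate, so they are equal. Take $x=y_1-t_1\Phi d$.
\end{proof}

\subsection{Ramsey sets in $\ell_p$}

The remaining arguments for Theorem \ref{lp} are adaptations of the product theorem and the spherical colourings of \cite{EGM}; for products in the density setting, compare \cite{FR}.

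\begin{proof}[Proof of Theorem \ref{lp}]
In cases (i) and (ii) we can choose $k\ge2$ and sets $S_1,\dots,S_l\subset\R$ of size $k$ such that $P\subseteq S_1\times\dots\times S_l$ and $p$ is not an even integer less than $k$. We prove the statement for this product, including the assertion about affine embeddings, by induction on $l$. For $l=1$ it follows from Proposition \ref{unit} and Lemma \ref{box}.

Let $l>1$ and $P'=S_1\times\dots\times S_{l-1}$. Let $X_1\subset\ell_p^{n_1}$ be a finite set which works for $P'$ and $\epsilon/2$, and let $K$ be the number of maps $P'\to X_1$. Let $X_2\subset\ell_p^{n_2}$ work for $S_l$ and $\epsilon/(2K)$. Suppose $A\subseteq X_1\times X_2\subset\ell_p^{n_1+n_2}$ has density at least $\epsilon$. For a proportion at least $\epsilon/2$ of the points of $X_2$, the fibre of $A$ has density at least $\epsilon/2$ in $X_1$, and so contains a copy of $P'$. The same copy occurs over a proportion at least $\epsilon/(2K)$ of the points, and these points include a copy of $S_l$. The product of the two affine isometric embeddings is as required.

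For (iii), take $p+1$ collinear points of $P$, at positions $t_0,\dots,t_p$ along their line. By strict convexity, any isometric copy of them has the form $x_j=x+t_jd$ with $\|d\|_p=1$. Let $\lambda_j=\prod_{i\ne j}(t_j-t_i)^{-1}$. If $f$ is a polynomial of degree at most $p$, then $\sum_j\lambda_jf(t_j)$ is its coefficient of $t^p$. Applying this to $f=1$ and to $f(t)=\|x+td\|_p^p$ gives
\[\sum_{j=1}^p\lambda_j\bigl(\|x_j\|_p^p-\|x_0\|_p^p\bigr)=1.\]
Colour a point $y$ by the residues modulo $2p$ of the integers $\lfloor p\lambda_j\|y\|_p^p\rfloor$, for $1\le j\le p$. This uses at most $(2p)^p$ colours in every dimension. If the $x_j$ all had the same colour, each summand would be at distance less than $1/p$ from an even integer. So the sum could not be $1$.
\end{proof}

\begin{remarks}\label{two}
Suppose $p$ is even, and colour $y$ according to whether the fractional part of $\sqrt2\,\|y\|_p^p$ is less than $1/2$. If $\|d\|_p=1$, then $\sqrt2\,\|x+td\|_p^p$ is a polynomial in $t$ of degree $p$ with leading coefficient $\sqrt2$. Weyl's equidistribution theorem is uniform in the other coefficients. So there is a length, depending only on $p$, beyond which no progression of unit gap is monochromatic. By Theorem \ref{lp}(i) there is no such length for any other $p$, whatever the number of colours.
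\end{remarks}

\subsection{Further examples}

Recall that $\ell_p$ is \emph{finitely representable} in $Y$ if each $\ell_p^K$ embeds linearly in $Y$ with distortion arbitrarily close to $1$. We use Brouwer's fixed point theorem to turn approximate distances into exact ones, as is done for equilateral sets in \cite{SV}.

\begin{proof}[Proof of Theorem \ref{banach}]
We may assume that $|S|=k\ge2$. Take $D=D_1\cup\dots\cup D_m$ from Proposition \ref{unit}, with $\epsilon/2$ in place of $\epsilon$. By Lemma \ref{box}, it suffices to find a linear map $\R^{mn}\to Y$ which sends every $d\in D$ to a unit vector. By Proposition \ref{unit}, the elements of $D$ are non-zero, and two of them which are proportional agree up to sign.

Let $\mathcal F$ be the space of real functions on $D$ which take equal values at $d$ and $-d$ whenever both lie in $D$. Let $\mathcal C\subset\mathcal F$ be the convex cone generated by the functions $d\mapsto|\xi\cdot d|^p$, for $\xi\in\R^{mn}$. Equivalently, $\mathcal C$ consists of the functions $d\mapsto\|\Psi d\|_p^p$, where $\Psi$ is a linear map into some $\ell_p^K$. As $p$ is not an even integer, $\xi\mapsto|\xi\cdot d|^p$ fails to be smooth exactly on the hyperplane $d^\perp$. So these functions of $\xi$, one for each $d\in D$ up to sign, are linearly independent. Hence $\mathcal C$ spans $\mathcal F$ and has non-empty interior.

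We claim that the constant function $\mathbf1$ is an interior point. Permutations of the coordinates within each of the $m$ blocks preserve $\mathcal C$ and act transitively on each $D_r$. By averaging, there is an interior point $v$ which is constant on each $D_r$. For small $t>0$, we can prescribe the values of $\mathbf1-tv$ in \eqref{weights} and still obtain positive $w_r$. Thus $\mathbf1-tv\in\mathcal C$, and adding $tv$ proves the claim.

So there is a simplex with vertices $y_i\in\mathcal C$ which contains the closed sup-norm ball $B$ in $\mathcal F$ with centre $\mathbf1$ and some radius $\theta\in(0,1)$. Choose $\Psi_i$ with $\|\Psi_id\|_p^p=y_i(d)$. If $y\in B$ has barycentric coordinates $b_i(y)$, put $\Psi_y=\bigoplus_ib_i(y)^{1/p}\Psi_i$. This is a linear map into a fixed $\ell_p^K$, it depends continuously on $y$, and $\|\Psi_yd\|_p^p=y(d)$.

Choose a linear map $\iota:\ell_p^K\to Y$ with $\bigl|\|\iota z\|^p-\|z\|_p^p\bigr|\le\frac\theta2\|z\|_p^p$ for all $z$. Then
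\[y\mapsto\bigl(1+y(d)-\|\iota\Psi_yd\|^p\bigr)_{d\in D}\]
maps $B$ continuously into itself. At a fixed point, $\|\iota\Psi_yd\|=1$ for all $d\in D$.
\end{proof}

\begin{remarks}
Let $Y$ be infinite-dimensional, let $p_Y$ be the supremum of its types and let $q_Y$ be the infimum of its cotypes. By the Maurey--Pisier Theorem \cite{MP}, both $\ell_{p_Y}$ and $\ell_{q_Y}$ are finitely representable in $Y$, and if $q_Y=\infty$ then so is every $\ell_p$. Thus Theorem \ref{banach} applies unless $p_Y=2$ and $q_Y$ is an even integer. The spaces $\ell_2,\ell_4,\dots$ show that some such exception is needed.
\end{remarks}

\section{Measurable sets in a fixed dimension}\label{sec4}

\subsection{All large gaps}

Use the notation of Theorem \ref{meas}. Choose $\epsilon>0$ and cubes $Q_i\subset\R^l$, with side lengths tending to infinity, such that $|A\cap Q_i|\ge\epsilon|Q_i|$. Let $f_i$ be the indicator function of $A\cap Q_i$ and put
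\[c_i(d)=\frac1{|Q_i|}\int_{\R^l}\prod_{j\le k}f_i(x+\phi_j(d))\,dx.\]
This is a continuous function $\R^n\to[0,1]$. We write $\lim_i$ for the limit along a fixed non-principal ultrafilter. Take $m,\delta$ from Lemma \ref{szem} and put $\delta_1=\delta/m^2$.

As in \cite{CMP,DK}, we compare a sphere with a thin shell around it. Those papers control the shell using estimates for multilinear singular integrals. Instead, we pass to a measure-preserving system, in the manner of \cite{FKW}, and use Tao's theorem \cite{Tao2}. This implies that, for commuting invertible measure-preserving transformations $T_j$, the Ces\`aro averages of $r\mapsto\mu(\bigcap_jT_j^{-r}B)$ converge.

\begin{lemma}\label{shell}
If $w$ is a compactly supported probability density on $\R^n$, then
\[\liminf_{\lambda\to\infty}\ \lim_i\int c_i(\lambda u)w(u)\,du\ge\delta_1.\]
\end{lemma}

\begin{proof}
Choose $x$ uniformly in $Q_i$ and, independently, $u$ with density $w$. Consider the law of
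\[\Bigl(1_A\bigl(x+\textstyle\sum_jz_j\phi_j(u)\bigr)\Bigr)_{z\in\Z^k}\in\{0,1\}^{\Z^k}.\]
As $u$ is bounded, the limit $\mu$ of these laws is invariant under the shifts $T_1,\dots,T_k$. The event $B$ that the coordinate at $0$ equals $1$ has $\mu(B)\ge\epsilon$. For integers $r$ we have
\[\Gamma(r):=\lim_i\int c_i(ru)w(u)\,du=\mu\Bigl(\bigcap_jT_j^{-r}B\Bigr).\]
Let $\Gamma_\infty$ be the Ces\`aro limit of $\Gamma$. Applying Lemma \ref{szem} to $T_1^s,\dots,T_k^s$ and summing over $s\le N$ gives $m\sum_{r\le mN}\Gamma(r)\ge N\delta$. So $\Gamma_\infty\ge\delta_1$.

For fixed $\theta>0$, the average of $\Gamma(r)$ over the integers $r\in[\lambda,(1+\theta)\lambda]$ tends to $\Gamma_\infty$ as $\lambda\to\infty$. Each of these values differs from $\lim_i\int c_i(\lambda u)w(u)\,du$ by at most $\sup_{1\le t\le1+\theta}\|w_t-w\|_1$, where $w_t$ is the density of $tu$. This supremum tends to $0$ with $\theta$.
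\end{proof}

Fix a smooth probability density $\psi$ with compact support in $(1,2)$, and let $\Psi(u)=\psi(u_1)\cdots\psi(u_n)$. The image of $\Psi(u)\,du$ under $u\mapsto\|u\|_p^p$ has a continuous density $g$.

\begin{proposition}\label{lip}
There is $C_0$, depending only on $k,p,n,\psi$, such that for each $\lambda>0$ and all sufficiently large $i$, the image of $c_i(\lambda u)\Psi(u)\,du$ under $u\mapsto\|u\|_p^p$ has a $C_0$-Lipschitz density $g_{i,\lambda}$.
\end{proposition}

The proof is postponed to Section \ref{tech}.

\begin{proof}[Proof of Theorem \ref{meas}]
Choose $s_0$ with $g(s_0)>0$. Choose $\theta>0$ such that $C_0\theta<\delta_1g(s_0)/4$ and $g\ge g(s_0)/2$ on $U=[s_0-\theta,s_0+\theta]$. Let $w$ be the density $\Psi$ conditioned on $\|u\|_p^p\in U$. By Lemma \ref{shell}, for every sufficiently large $\lambda$ there are arbitrarily large $i$ with
\[\int_Ug_{i,\lambda}=\Bigl(\int_Ug\Bigr)\int c_i(\lambda u)w(u)\,du\ge\frac{\delta_1}2\int_Ug.\]
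So the mean of $g_{i,\lambda}$ on $U$ is at least $\delta_1g(s_0)/4$, and Proposition \ref{lip} gives $g_{i,\lambda}(s_0)>0$.

Suppose $c_i(\lambda u)=0$ for all $u\in[1,2]^n$ with $\|u\|_p^p=s_0$. By uniform continuity we would have $g_{i,\lambda}(s)\le o(1)g(s)$ as $s\to s_0$, a contradiction. Thus $c_i(d)>0$ for some $d$ with $\|d\|_p=\lambda s_0^{1/p}$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{lip}}\label{tech}

The estimate is of the same kind as the Gowers norm estimates in \cite{CMP,DK}. Implied constants depend only on $k,p,n,\psi$.

\begin{proof}
Let $F_\xi(t)=\psi(t)\exp(-\sqrt{-1}\,\xi t^p)$ and $W_\xi(u)=F_\xi(u_1)\cdots F_\xi(u_n)$. The Fourier transform of the measure in question is
\[I(\xi)=\int c_i(\lambda u)W_\xi(u)\,du.\]
As $|I(\xi)|\le1$, it is enough, by Fourier inversion, to show that $|I(\xi)|\ll|\xi|^{-3}$ for $|\xi|\ge1$.

Write $u=a_1+\dots+a_k$, and integrate over $a_1,\dots,a_{k-1}\in[0,1]^n$ and $a_k\in[2-k,2]^n$. For each choice of $a_1,\dots,a_{k-1}$ this covers the support of $W_\xi$, so the value of the integral is unchanged. As in Lemma \ref{generic}, substitute $x=y-\lambda\sum_j\phi_j(a_j)$ in the definition of $c_i$. The $j$-th factor is then bounded by $1$ and does not involve $a_j$. If $i$ is large in terms of $\lambda$, only a set of $y$ of measure at most $2|Q_i|$ contributes.

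For each such $y$, apply the Cauchy--Schwarz inequality once for each $j$, duplicating $a_j$ and discarding the $j$-th factor. Let $h_j$ be the difference between the two copies of $a_j$, for $j<k$, and integrate over the two copies of $a_k$ first. As $W_\xi$ is a product over coordinates, we obtain $|I(\xi)|^{2^k}\ll J(\xi)^n$, where
\[J(\xi)=\int_{[-1,1]^{k-1}}\Bigl|\int\Delta_{h_1}\cdots\Delta_{h_{k-1}}F_\xi(t)\,dt\Bigr|^2dh\]
and $\Delta_hF(t)=F(t+h)\overline{F(t)}$.

The inner integrand has a smooth amplitude with bounded derivative. It is supported in the interval of those $t$ for which $t+\omega\cdot h\in(1,2)$ for all $\omega\in\{0,1\}^{k-1}$. Its phase is $\xi\Theta(t)$, where
\[\Theta'(t)=\pm\,p(p-1)\cdots(p-k+1)\,h_1\cdots h_{k-1}\int_{[0,1]^{k-1}}(t+s\cdot h)^{p-k}\,ds.\]
The constant in front is non-zero, by our assumption on $p$. So on this interval $|\Theta'|\gg|h_1\cdots h_{k-1}|$ and $|\Theta''|\ll|h_1\cdots h_{k-1}|$. Integration by parts shows that the inner integral is $\ll\min(1,|\xi h_1\cdots h_{k-1}|^{-1})$. Its square is therefore $\ll|\xi h_1\cdots h_{k-1}|^{-1/2}$, which is integrable in $h$. Hence $J(\xi)\ll|\xi|^{-1/2}$, and for $|\xi|\ge1$ we have $|I(\xi)|\ll|\xi|^{-n/2^{k+1}}\le|\xi|^{-3}$.
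\end{proof}

\end{document}
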